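\documentclass[a4paper,11pt]{amsart}

\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\renewcommand{\d}{\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prp}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}
\newtheorem{ex}{Example}

\subjclass[2020]{Primary 53C24; Secondary 53C22, 53D25, 37K10}
\keywords{geodesic flows, conjugacy rigidity, length spectrum, Zoll metrics, twistor space}
\numberwithin{equation}{section}

\title[Flexibility of geodesic flows]{Flexibility of geodesic flows on surfaces}
\author{Claude}
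\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that no Riemannian metric on the $2$-sphere is determined by its geodesic flow. Arbitrarily close to any given metric there are families of pairwise non-isometric metrics, with any number of parameters, whose geodesic flows are smoothly conjugate to the given one. The same holds for every non-flat torus, every projective plane of non-constant curvature and every Klein bottle without Killing fields. As a corollary, the only conjugacy rigid metrics on the sphere, the projective plane and the torus are the round projective planes and the flat tori.
\end{abstract}
\maketitle

\section{Introduction}

Two Riemannian metrics on a closed surface $\Sigma$ have \textit{conjugate geodesic flows} if a diffeomorphism between their unit cotangent bundles carries one flow to the other, without change of time. A metric is \textit{conjugacy rigid} if it is isometric to every metric on $\Sigma$ whose geodesic flow is conjugate to its own. Negatively curved metrics are conjugacy rigid by the work of Otal~\cite{Otal} and Croke~\cite{Croke}, and rigidity also holds among Anosov metrics~\cite{GLP}. Flat tori are rigid~\cite{Croke}, and so is the round projective plane~\cite{Green,Pries}. The round sphere is not. Zoll~\cite{Zoll} found other spheres with only closed geodesics, Guillemin~\cite{Guillemin} showed that every odd function is tangent to a conformal deformation through such metrics, and Weinstein proved that the resulting flows are conjugate to the round one (see~\cite[Chapter 4]{Besse}, and~\cite{LM} for a twistor description). Further non-rigid metrics appear in~\cite{AM,CK}. All examples known to us have special geometry: their geodesics are closed, or they contain a piece with a symmetry or with separation of variables. They leave open whether a typical metric on the sphere or the torus is determined by its geodesic flow.

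The parallel question for unparametrised geodesics was studied by Mettler~\cite{Mettler}. A conformal connection on a closed oriented surface defines a holomorphic curve in a twistor space, and he computes the degree of its normal bundle to be $2\chi(\Sigma)$. This yields rigidity for $\chi(\Sigma)<0$, whereas on the sphere it places \emph{every} conformal connection in a non-trivial family with the same geodesics.

Here we show that geodesic flows are flexible for the same reason. Let $g$ be any smooth metric on a closed surface with $\chi(\Sigma)\geq 0$, other than a round projective plane, a flat torus or a Klein bottle with a non-zero Killing field. We prove that $g$ can be deformed, without changing the conjugacy class of its geodesic flow, into families of pairwise non-isometric metrics with arbitrarily many parameters (Theorem~\ref{flex}). This determines all conjugacy rigid metrics on $S^2$, $\RP^2$ and $T^2$: there are none besides the classical ones (Corollary~\ref{rigid}). In particular, no metric on $S^2$ is determined by its length spectrum, and no non-flat metric on $T^2$ is determined by its marked length spectrum, even locally. Klein bottles with a Killing field are not decided by our method.

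The deformations are generated by Hamiltonians which are polynomial in the momenta. Their leading coefficients are holomorphic sections of powers of the tangent bundle, and these exist precisely when $\chi(\Sigma)\geq 0$. Each such section defines a non-local evolution equation for the conformal factor. We solve it for arbitrary smooth initial data, which gives a version of Guillemin's theorem at every metric (Theorem~\ref{integrate}). A stationary solution has a polynomial first integral, and we show that there are too few of those for the deformations to be trivial.

On the torus the evolution equations are known: they form the dispersionless Veselov--Novikov hierarchy~\cite{KM,Krichever}, and their description by canonical transformations goes back to these works. Their relation to integrable geodesic flows is discussed by Taimanov~\cite{Taimanov}. Agapov, Bialy and Mironov~\cite{ABM} combined a flow of this type with the Cauchy--Kovalevskaya theorem to deform Liouville metrics into integrable magnetic systems. To our knowledge, the equations on the sphere, the existence theory for smooth data on closed surfaces and the consequences for conjugacy rigidity are new.

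\section{Geodesic flows and infinitesimal deformations}

In this section we describe the infinitesimal deformations that will be integrated later. Throughout, $\Sigma$ is a closed connected surface, all objects are smooth, and $n$ is an odd positive integer. For a metric $g$ we write $\pi:S_g\to\Sigma$ for the unit cotangent bundle, $X_g$ for the generator of the geodesic flow and $\vartheta$ for the Liouville form. Functions on $\Sigma$ are identified with their pullbacks to $S_g$.

\subsection{Canonical transformations}

We produce conjugacies by the following standard device.

\begin{lemma}\label{moser}
Let $g_t=\e^{2\phi_t}\hat g$, for $t\in[0,t_0]$, be a family of conformal metrics and let $u_t$ be a family of functions on $S_{g_t}$ satisfying
\begin{equation}\label{cohom}
\partial_t\phi_t=X_{g_t}u_t.
\end{equation}
Then there is a family of diffeomorphisms $\Psi_t:S_{g_0}\to S_{g_t}$ with $\Psi_0=\mathrm{Id}$ which preserve $\vartheta$ and conjugate the geodesic flows. It depends smoothly on any further parameters present.
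\end{lemma}

\begin{proof}
Let $\rho_t$ be the $g_t$-norm on $T^*\Sigma\setminus 0$ and let $w_t$ be the extension of $u_t$ that is positively homogeneous of degree one. The Hamiltonian vector field of $-w_t$ commutes with dilations. Hence its flow $\Psi_t$ exists for all $t\in[0,t_0]$ and preserves $\vartheta$. On $S_{g_t}$ the Hamiltonian vector field of $\rho_t$ is $X_{g_t}$. By skew-symmetry of the Poisson bracket, the derivative of $\rho_t$ along the Hamiltonian vector field of $-w_t$ therefore equals $X_{g_t}u_t$ on $S_{g_t}$. Since $\partial_t\rho_t=-(\partial_t\phi_t)\rho_t$, equation~\eqref{cohom} says that the total derivative of $\rho_t$ along the flow vanishes on $S_{g_t}$. By homogeneity it vanishes everywhere. Thus $\rho_t\circ\Psi_t=\rho_0$, and the claim follows.
\end{proof}

Let $\cP_n$ be the space of real functions on $S_g$ whose restriction to each fibre is a homogeneous polynomial of degree $n$. We put
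$$
\cK_n(g)=\{u\in\cP_n : X_gu=0\},\qquad \cF_n(g)=C^\infty(\Sigma)\cap X_g\cP_n.
$$
The first space consists of the polynomial first integrals of degree $n$. In view of Lemma~\ref{moser}, the elements of the second are infinitesimal deformations of $g$ that do not change the geodesic flow.

\subsection{Polynomial Hamiltonians}

Let $\Sigma$ be oriented and let $T$ denote its holomorphic tangent bundle. In a holomorphic coordinate write $g=\lambda|\d z|^2$, and write covectors as $\Re(p\,\d z)$. Then $S_g=\{|p|^2=\lambda\}$, and on $S_g$ Hamilton's equations read $\dot z=1/p$ and $\dot p=\lambda_z/\lambda$. On Laurent polynomials in $p$, the operator $\lambda X_g$ is thus the derivation
$$
\cX=p\,\partial_{\bar z}+\frac{\lambda}{p}\,\partial_z+\lambda_z\,\partial_p.
$$
A section $a$ of $T^j$ defines a function $ap^j$ on $T^*\Sigma$, and we have
\begin{equation}\label{ladder}
\cX(ap^j)=a_{\bar z}\,p^{j+1}+(\delta_g a)\,p^{j-1},\qquad \delta_ga=\lambda^{1-j}\partial_z(\lambda^ja).
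\end{equation}
This is the familiar splitting of the geodesic vector field~\cite{GK}. The expression $\delta_ga$ is a well-defined $(0,\!1)$-form with values in $T^{j-2}$.

Every $u\in\cP_n$ can be written uniquely as
$$
u=\Re\left(a_np^n+a_{n-2}p^{n-2}+\cdots+a_1p\right),\qquad a_j\in\Gamma(T^j).
$$
By~\eqref{ladder}, $X_gu$ is a function on $\Sigma$ if and only if
\begin{equation}\label{system}
\bar\partial a_n=0,\qquad \bar\partial a_{j}+\delta_ga_{j+2}=0\quad (j=1,3,\ldots,n-2),
\end{equation}
and in that case
\begin{equation}\label{value}
X_gu=\lambda^{-1}\Re\,\delta_ga_1.
\end{equation}

\begin{rmk}
If $\chi(\Sigma)<0$, then $T^j$ has no non-zero holomorphic sections for $j>0$, so~\eqref{system} forces $u=0$. This is Kolokoltsov's argument~\cite{Kolokoltsov}. The link with~\cite{Mettler} is as follows. The vector fields $\cX$ and $\partial_{\bar p}$ define a complex structure on $\{|p|^2>\lambda\}$. After adding the curve $p=\infty$, one obtains a double cover of the twistor space of $g$, branched along the holomorphic curve defined by $[g]$ (compare~\cite{BP}). The normal bundle of the latter curve is $T^2$, of degree $2\chi(\Sigma)$, and~\eqref{system} is the Cauchy--Riemann equation for a principal part along $p=\infty$. We will not need this interpretation.
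\end{rmk}

\subsection{Surfaces of non-negative Euler characteristic}\label{param}

On the sphere there is no obstruction to solving~\eqref{system}. On a torus $\C/\Gamma$ the obstructions vanish because of a formal first integral, which is well known in the theory of dispersionless hierarchies. By a \textit{formal series} we mean an expression $\sum_{j\leq m}b_jp^j$ with coefficients $b_j\in C^\infty(\C/\Gamma,\C)$.

\begin{lemma}\label{formal}
For every metric $\lambda|\d z|^2$ on $\C/\Gamma$ there is a formal series $\kappa=p+O(p^{-1})$, odd in $p$, with $\cX\kappa=0$. Every formal series annihilated by $\cX$ is a Laurent series in $\kappa^{-1}$ with constant coefficients.
\end{lemma}

\begin{proof}
We first find series $P=k+\sum P_jk^{-j}$ and $Q=\sum Q_jk^{-j}$, summed over odd $j\geq1$, such that
$$
PQ=\lambda\qquad\text{and}\qquad P_{\bar z}=Q_z.
$$
The first equation gives $Q_1=\lambda$ and expresses $Q_{j+2}$ in terms of the $P_i,Q_i$ with $i\leq j$. The second can be solved for $P_j$ once $Q_j$ is known, because $\partial_zQ_j$ has mean zero. Let $k=\kappa(z,p)$ be the inverse series of $p=P(z,k)$. Then $\kappa_z=-\kappa_pP_z$ and $\kappa_{\bar z}=-\kappa_pP_{\bar z}$, so that
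$$
\cX\kappa=\kappa_pP\left(\partial_z(\lambda/P)-P_{\bar z}\right)=0.
$$
By~\eqref{ladder}, the leading coefficient of a formal series annihilated by $\cX$ is holomorphic, hence constant. The last claim follows by successively subtracting constant multiples of powers of $\kappa$.
\end{proof}

Let now $\Sigma$ be the sphere or a torus. Fix a conformal metric $\hat g$ of constant curvature and write $g=\e^{2\phi}\hat g$. We abbreviate $\delta_g$ to $\delta_\phi$, so that
\begin{equation}\label{delta}
\delta_\phi a=\e^{2(1-j)\phi}\,\delta_0\big(\e^{2j\phi}a\big),\qquad a\in\Gamma(T^j).
\end{equation}
All $L^2$-products are taken with respect to $\hat g$. Let $G$ be the generalised inverse of $\bar\partial$ on $T^j$. It inverts $\bar\partial$ on the orthogonal complement of the kernel and vanishes on the orthogonal complement of the image. It is a classical pseudodifferential operator of order $-1$. Put
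$$
\cV_n=H^0(\Sigma,T)\oplus H^0(\Sigma,T^3)\oplus\cdots\oplus H^0(\Sigma,T^n),
$$
regarded as a real vector space.

\begin{lemma}\label{solve}
For every $\phi$ and every $\alpha=(\alpha_j)\in\cV_n$, the system~\eqref{system} has a unique solution such that $\alpha_j$ is the orthogonal projection of $a_j$ to $H^0(\Sigma,T^j)$. It is given by
\begin{equation}\label{recursion}
a_n=\alpha_n,\qquad a_j=\alpha_j-G\,\delta_\phi a_{j+2}.
\end{equation}
\end{lemma}

\begin{proof}
Any such solution satisfies~\eqref{recursion}, which proves uniqueness. On the sphere $H^1(\Sigma,T^j)=0$, so $\bar\partial G=\mathrm{Id}$ and~\eqref{recursion} solves~\eqref{system}. On a torus let $m\leq n$ be odd and positive. Since $\cX\kappa^m=0$, the coefficients of the positive powers of $p$ in $\kappa^m$ solve~\eqref{system}, and the leading one is $1$. Complex linear combinations of these solutions realise every $\alpha$.
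\end{proof}

We denote the corresponding element of $\cP_n$ by $u(\phi,\alpha)$ and define
$$
N(\phi,\alpha)=X_g\,u(\phi,\alpha)\in C^\infty(\Sigma).
$$
The map $N(\phi,\cdot):\cV_n\to\cF_n(g)$ is linear and surjective, with kernel isomorphic to $\cK_n(g)$. Isometries of $\hat g$ act on $\cV_n$ by pulling back the functions $\Re(\alpha_jp^j)$. By the uniqueness in Lemma~\ref{solve}, both $u$ and $N$ are equivariant under all isometries of $\hat g$, including those that reverse the orientation.

If $\Sigma$ is a projective plane or a Klein bottle, we work on the orientable double cover, choosing $\hat g$ invariant under the deck transformation $\sigma$. Then $\sigma$ acts on $\cV_n$ as a conjugate-linear involution. The statements of the previous paragraph about $\cF_n(g)$ and $\cK_n(g)$ hold with $\cV_n$ replaced by the fixed subspace $\cV_n^\sigma$, which has half the real dimension.

\begin{ex}
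By Lemma~\ref{moser}, the equation we have to solve is $\partial_t\phi=N(\phi,\alpha)$. For $n=1$ it pulls the metric back along a conformal vector field. For $n=3$ and $\alpha_3=1$ on a torus it is the dispersionless Veselov--Novikov equation
$$
\lambda_t=2\Re\,\partial_z(\lambda a_1),\qquad \partial_{\bar z}a_1=-3\lambda_z.
$$
Its stationary solutions are the metrics with a cubic integral of the corresponding leading term~\cite{Taimanov}.
\end{ex}

\section{Flexibility and rigidity of geodesic flows}

\subsection{Integrating the deformations}

Let $\Sigma$ be the sphere or a torus, and fix $n$. The map $N$ is non-local and loses one derivative. However, its linearisation is skew-adjoint to leading order, so that the energy method for symmetric hyperbolic equations~\cite[Chapter 16]{Taylor} can be adapted. We write $\|\cdot\|_s$ for the norm of the Sobolev space $H^s$ and $L=\partial_\phi N(\phi,\alpha)$ for the linearisation.

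\begin{lemma}\label{estimates}
There is an integer $s_0\geq4$ such that the following holds.
\begin{itemize}
\item[(i)] For every integer $s\geq 2$, the maps $a_j$ and $N$ extend to smooth maps from $H^s\times\cV_n$ to $H^s$ and $H^{s-1}$ respectively. Their derivatives of all orders are bounded on bounded sets.
\item[(ii)] For $l\geq1$ we have
$$
\|\partial_\phi^lN(\phi,\alpha)(\psi_1,\ldots,\psi_l)\|_0\leq C_l\,\|\psi_1\|_1\|\psi_2\|_4\cdots\|\psi_l\|_4.
$$
\item[(iii)] For real-valued $\psi$ we have $|\langle L\psi,\psi\rangle_{L^2}|\leq C\|\psi\|_0^2$.
\end{itemize}
The constants in \textup{(ii)} and \textup{(iii)} are uniform for smooth $(\phi,\alpha)$ in a bounded subset of $H^{s_0}\times\cV_n$.
\end{lemma}

\begin{proof}
For $s\geq 2$ the space $H^s$ is a Banach algebra, and it acts continuously by multiplication on $H^{s'}$ for $0\leq s'\leq s$. Moreover, $\delta_0$ maps $H^s$ to $H^{s-1}$ and $G$ maps $H^{s-1}$ to $H^s$. Thus (i) follows from~\eqref{value}, \eqref{delta} and~\eqref{recursion}.

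Let a dot denote the derivative with respect to $\phi$ in the direction $\psi$. The same formulae give $\dot a_n=0$ and
$$
\aligned
\dot a_{j-2}&=-G\big(\delta_\phi(\dot a_j+2j\psi a_j)+2(1-j)\psi\,\delta_\phi a_j\big),\\
L\psi&=\Re(A\psi)-2N\psi,\qquad\text{where}\quad A\psi=\lambda^{-1}\delta_\phi(\dot a_1+2\psi a_1).
\endaligned
$$
Hence $A$ is a finite sum of compositions of the fixed operators $G$ and $\delta_0$ with multiplication operators. The multipliers are powers of $\e^{\phi}$, the $a_j$, the $\delta_\phi a_j$ and fixed sections. By (i) they are smooth functions of $(\phi,\alpha)\in H^4\times\cV_n$ with values in $H^3$, and so is $N$. It follows that $L$ is a smooth function on $H^4\times\cV_n$ with values in the bounded operators $H^1\to L^2$, whose derivatives are bounded on bounded sets. This is (ii).

For smooth $\phi$, each of the compositions making up $A$ is a complex-linear classical pseudodifferential operator of order at most one. Those of order one contain the factor $\delta_0$ once more often than the factor $G$. The principal symbols of $\delta_0$ and $G$ are odd in the covector, hence so are the principal symbols of these compositions, whatever the multipliers are. Passing to the transpose $A^{\mathrm t}$ with respect to the bilinear $L^2$-pairing changes the sign of the covector in the principal symbol. Therefore $A+A^{\mathrm t}$ has order zero. Composition and transposition are continuous in the pseudodifferential calculus, so the $L^2$-operator norm of $A+A^{\mathrm t}$ is bounded in terms of finitely many $C^k$-norms of the multipliers. By (i) and the Sobolev embedding, it is bounded in terms of $\|\phi\|_{s_0}$ and $|\alpha|$ for some $s_0$. Since $2\int(A\psi)\psi=\int((A+A^{\mathrm t})\psi)\psi$, we obtain (iii).
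\end{proof}

\begin{prp}\label{cauchy}
Let $\phi_0\in C^\infty(\Sigma)$. There are $t_0>0$ and a smooth function $\phi$ on $[0,t_0]\times\{\alpha\in\cV_n:|\alpha|<1\}\times\Sigma$ such that
\begin{equation}\label{flow}
\partial_t\phi=N(\phi,\alpha),\qquad \phi|_{t=0}=\phi_0.
\end{equation}
If $\phi_0$ and $\alpha$ are invariant under an isometry $\sigma$ of $\hat g$, then so is $\phi(t,\alpha)$.
\end{prp}

\begin{proof}
Let $\Pi_m$ be the orthogonal projection to the sum of the first $m$ eigenspaces of the Laplacian of $\hat g$. In the image of $\Pi_m$ consider the ordinary differential equation
\begin{equation}\label{galerkin}
\partial_t\phi=\Pi_mN(\phi,\alpha),\qquad\phi|_{t=0}=\Pi_m\phi_0.
\end{equation}
Its solution is smooth in $(t,\alpha)$ and has the stated invariance. We bound all its derivatives independently of $m$.

Take the operators given by a basis of the Killing fields of $\hat g$, together with the partial derivatives in linear coordinates on $\cV_n$. Write $Y^I$ for a word of length $|I|$ in these operators, and set
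$$
E_s(t,\alpha)=1+\sum_{|I|\leq s}\|Y^I\phi(t,\alpha)\|_0^2.
$$
The Killing fields span every tangent space, so $\|Y^J\phi\|_i^2$ is bounded by a constant times $E_{|J|+i}$. For a Killing field $Y$, equivariance gives
$$
Y\big(N(\phi,\alpha)\big)=L(Y\phi)+N(\phi,Y\alpha).
$$
The derivative in the direction of a basis vector $\alpha'$ of $\cV_n$ obeys the same rule, with last term $N(\phi,\alpha')$. The derivatives of $N$ are equivariant as well. By induction, for $1\leq|I|\leq s$ the difference $Y^I\big(N(\phi,\alpha)\big)-L(Y^I\phi)$ is a finite sum of terms
$$
\partial_\phi^lN(\phi,\alpha')\big(Y^{J_1}\phi,\ldots,Y^{J_l}\phi\big),\qquad l\geq0,\quad |J_i|<|I|,\quad \textstyle\sum_i|J_i|\leq|I|,
$$
where $\alpha'$ stays in a bounded subset of $\cV_n$. The terms with $l=0$ are bounded by Lemma~\ref{estimates}(i). In the others we may assume that $J_1$ is a longest word. Then $|J_1|+1\leq s$ and $|J_i|\leq s/2$ for $i\geq2$, and we apply (ii).

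The projection $\Pi_m$ commutes with $Y^I$, so that
$$
\partial_t\|Y^I\phi\|_0^2=2\big\langle Y^I\big(N(\phi,\alpha)\big),Y^I\phi\big\rangle_{L^2}.
$$
Using (iii) for the term $L(Y^I\phi)$, and (i) for the empty word, we arrive at
\begin{equation}\label{energy}
\partial_tE_s\leq C_s(E_{s'})\,E_s,\qquad s'=\max\left(s_0,\lfloor s/2\rfloor+4\right).
\end{equation}
Here $C_s$ is a non-decreasing function that does not depend on $m$ or on $\alpha$. The initial values of $E_s$ are bounded independently of $m$ and $\alpha$ too.

For $s=\max(s_0,8)$ we have $s'\leq s$. Hence~\eqref{energy} yields a time $t_0>0$, independent of $m$ and $\alpha$, up to which the solution exists and this $E_s$ is uniformly bounded. For every larger $s$ we have $s'<s$. By Gronwall's inequality and induction, all $E_s$ are uniformly bounded on the same interval $[0,t_0]$. Derivatives involving $t$ are then bounded by~\eqref{galerkin} and (i). By the Arzel\`a--Ascoli theorem, a subsequence converges with all derivatives as $m\to\infty$, and its limit solves~\eqref{flow}.
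\end{proof}

We can now show that the infinitesimal deformations are unobstructed.

\begin{thm}\label{integrate}
Let $g$ be a metric on a closed surface $\Sigma$ with $\chi(\Sigma)\geq0$ and let $n$ be odd. There are a ball $B$ around $0$ in $\cF_n(g)$ and a smooth family of metrics $g_f=\e^{2\varphi_f}g$, for $f\in B$, such that
$$
\varphi_0=0,\qquad \left.\frac{\d}{\d s}\right|_{s=0}\varphi_{sf}=f,
$$
and such that the geodesic flow of every $g_f$ is conjugate to that of $g$. The conjugacies preserve the Liouville form, depend smoothly on $f$ and reduce to the identity for $f=0$.
\end{thm}

\begin{proof}
Suppose first that $\Sigma$ is oriented. Write $g=\e^{2\phi_0}\hat g$ and let $\phi(t,\alpha)$ be as in Proposition~\ref{cauchy}. Lemma~\ref{moser}, applied to $u_t=u(\phi(t,\alpha),\alpha)$, provides conjugacies between the geodesic flows of $g$ and of $\e^{2\phi(t_0,\alpha)}\hat g$. Since $N$ is linear in $\alpha$, we have $\phi(t,0)=\phi_0$. Differentiating~\eqref{flow} at $\alpha=0$ shows that the differential of $\phi(t_0,\cdot)$ at $0$ is $t_0N(\phi_0,\cdot)$. Choose a linear right inverse $f\mapsto\alpha(f)$ of this map on $\cF_n(g)$ and put $\varphi_f=\phi(t_0,\alpha(f))-\phi_0$.

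If $\Sigma$ is not orientable, we do the same on the double cover with $\alpha(f)\in\cV_n^\sigma$. Then $\phi$ and $u_t$ are $\sigma$-invariant, so the metrics and the conjugacies descend to $\Sigma$.
\end{proof}

\subsection{The sphere and the projective plane}

It remains to see that $\cF_n(g)$ is large. On the sphere $H^0(\Sigma,T^j)$ has complex dimension $2j+1$, so $\cV_n$ has real dimension $2\binom{n+2}{2}$. By~\S\ref{param} we obtain
\begin{equation}\label{count}
\dim\cF_n(g)+\dim\cK_n(g)=
\begin{cases}
2\binom{n+2}{2}&\text{if }\Sigma=S^2,\\[2pt]
\phantom{2}\binom{n+2}{2}&\text{if }\Sigma=\RP^2.
\end{cases}
\end{equation}
We thus need upper bounds for the number of first integrals. We say that $g$ has a \textit{crossing} if there are a point $y$ and a non-empty open set carrying two transverse foliations, all of whose leaves are arcs of geodesics that pass through $y$. The first bound in the next lemma is classical. Configurations of geodesics are used to constrain polynomial integrals in~\cite{KrM} as well.

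\begin{lemma}\label{bound}
We have $\dim\cK_n(g)\leq\binom{n+2}{2}$. If $g$ has a crossing, then $\dim\cK_n(g)\leq\binom{n+2}{2}-n$.
\end{lemma}

\begin{proof}
On each fibre an element $u\in\cK_n(g)$ is a binary form of degree $n$. If $u$ vanishes on the fibre over $x'$, then at any point $x$ it vanishes on the tangent lines of all geodesics joining $x$ to $x'$.

Let $U$ be a sufficiently small ball. Given distinct points $x_1,\ldots,x_i\in U$, the minimising geodesics from $x\in U$ to these points have $i$ distinct tangent lines at $x$, provided that $x$ avoids finitely many geodesic arcs. Choose $x_{i+1}$ to be such a point, and let $\cK^i$ be the space of integrals that vanish over $x_1,\ldots,x_i$. Restriction to the fibre over $x_{i+1}$ shows that $\dim\cK^i/\cK^{i+1}\leq n+1-i$ for $0\leq i\leq n$. An element of $\cK^{n+1}$ vanishes over a dense subset of $U$, hence over $U$. It then vanishes everywhere, since from any point an open set of directions leads to $U$. Summing over $i$ gives the first bound.

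In the presence of a crossing we first pass to the integrals that vanish over $y$. They form a subspace of codimension at most $n+1$. We take $U$ to be a small ball in the foliated set, and we let $x$ also avoid the local leaves of both foliations through $x_1,\ldots,x_i$. This gives two additional zeros at every step. Hence
$$
\dim\cK_n(g)\leq(n+1)+\sum_{i=0}^{n-2}(n-1-i)=\binom{n+2}{2}-n.\qedhere
$$
\end{proof}

\begin{lemma}\label{crossing}
If $g$ has no crossing, then all its geodesics are closed.
\end{lemma}

\begin{proof}
We identify vectors with covectors. For a unit vector $v$ let $\gamma_v$ be its geodesic and $c(v)$ its cut time. The function $c$ is continuous.

Fix $y$. Consider the pairs $(v,t)$, with $v$ a unit vector at $y$ and $t>0$, such that $\exp_y$ is a local diffeomorphism at $tv$ and $x=\gamma_v(t)$ is neither $y$ nor a cut point of $y$. These pairs are dense. Near such a point $x$ we have two foliations by geodesics through $y$. One is the image of the rays near $tv$, and the other consists of minimising geodesics. As there is no crossing, they are tangent at $x$. Writing $d$ for the distance from $x$ to $y$, we conclude that $\gamma_v(t-d)=y$ or $\gamma_v(t+d)=y$.

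Now let $(v,t)$ tend to $(v_0,c(v_0))$ through such pairs with $t>c(v)$. Then $d<t$ and $d\to c(v_0)$. There are no arbitrarily short geodesic loops, so the first alternative eventually fails. In the limit we get $\gamma_{v_0}(2c(v_0))=y$.

Hence the map $R(v)=\dot\gamma_v(\ell(v))$, where $\ell=2c$, satisfies $\pi\circ R=\pi$ on all of $S_g$. The function $\ell$ is smooth. Indeed, near $v_0$ it is a continuous solution of $h(\gamma_v(\ell))=h(\pi(v))$, where $h$ is any function with $\d h(R(v_0))\neq0$, and the implicit function theorem applies. The geodesic flow preserves $\vartheta$ and $\vartheta(X_g)=1$, so $R^*\vartheta=\vartheta+\d\ell$. Since $R$ preserves the fibres, $\ell$ is a function on $\Sigma$ and $R(v)=v+\d\ell$. This has unit length for all unit $v$ only if $\d\ell=0$. Thus $R$ is the identity.
\end{proof}

\subsection{The torus and the Klein bottle}

Here the number of first integrals is controlled by L\"uroth's theorem.

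\begin{lemma}\label{luroth}
Let $g=\lambda|\d z|^2$ be a metric on $\C/\Gamma$. Suppose that for some odd $n$ there are elements of $\cK_n(g)$ and of $\cK_{n+2}(g)$ with leading coefficients $a_n=1$ and $a_{n+2}=1$ respectively. Then $\lambda$ does not depend on $\Re z$.
\end{lemma}

\begin{proof}
Substituting $\bar p=\lambda/p$, the two integrals give Laurent polynomials
$$
F_1=p^n+\cdots+\lambda^np^{-n},\qquad F_2=p^{n+2}+\cdots+\lambda^{n+2}p^{-n-2}
$$
annihilated by $\cX$. By Lemma~\ref{formal} we have $F_i=f_i(\kappa)$ with $f_i\in\C((k^{-1}))$. For each fixed $z$, the substitution $k=\kappa(z,p)$ embeds the field $\C(f_1,f_2)$ into $\C(p)$. By L\"uroth's theorem this field is generated by a single element $\omega$. After a M\"obius transformation, $\omega$ has a pole at $k=\infty$. The order of the pole divides $n$ and $n+2$, so we may normalise $\omega=k+O(k^{-1})$. Then $f_i=R_i(\omega)$ for rational functions $R_1,R_2$ with leading terms $\omega^n$ and $\omega^{n+2}$ at infinity.

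The formal series $W=\omega(\kappa)=p+\mu(z)p^{-1}+\cdots$ satisfies $\cX W=0$ and is rational in $p$ for every $z$. A pole of $W$ is a pole of $F_1=R_1(W)$ of $n$ times the order. Hence $W$ has at most simple poles at $p=0,\infty$ and no others, that is, $W=p+\mu/p$. At a point where $\mu\neq0$, comparing leading terms at $p=0$ gives $\mu^n=\lambda^n$ and $\mu^{n+2}=\lambda^{n+2}$, and so $\mu=\lambda$. By continuity, either $\mu\equiv0$ or $\mu\equiv\lambda$. The constant term of $\cX W=0$ is $\lambda_z+\mu_{\bar z}=0$. In both cases it follows that $\lambda_z+\lambda_{\bar z}=0$.
\end{proof}

Collecting the four cases we obtain:

\begin{prp}\label{many}
For every odd $n$ the dimension of $\cF_n(g)$ is at least
\begin{itemize}
\item[(i)] $\binom{n+2}{2}$, if $g$ is any metric on the sphere;
\item[(ii)] $n$, if $g$ is a metric of non-constant curvature on the projective plane;
\item[(iii)] $\lfloor(n+1)/4\rfloor$, if $g$ is a non-flat metric on the torus, or a metric on the Klein bottle without non-zero Killing fields.
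\end{itemize}
\end{prp}

\begin{proof}
Part (i) follows from~\eqref{count} and Lemma~\ref{bound}. By a theorem of Pries~\cite{Pries}, which extends that of Green~\cite{Green}, a metric on $\RP^2$ all of whose geodesics are closed has constant curvature. In case (ii) the metric therefore has a crossing by Lemma~\ref{crossing}, and we conclude in the same way.

On a non-flat torus we rotate the coordinate $z$ so that $\lambda$ depends on $\Re z$. On the double cover of a Klein bottle we choose $z$ so that $\sigma(z)=\bar z+b$. Then $\lambda$ depends on $\Re z$, for otherwise $\partial_z+\partial_{\bar z}$ would descend to a Killing field. In both cases consider the space of those $\alpha\in\cV_n$ whose components are real constants. It has dimension $(n+1)/2$, and for the Klein bottle it equals $\cV_n^\sigma$. The dimension of the kernel of $N(\phi,\cdot)$ on this space is the number of indices $j$ that occur as the highest index with $\alpha_j\neq0$ for some $\alpha$ in the kernel. By Lemma~\ref{luroth}, two consecutive odd indices cannot both occur. This proves (iii).
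\end{proof}

\begin{rmk}
For the round sphere, equivariance shows that $\cF_n(g)$ is contained in the span of the spherical harmonics of odd degree at most $n$. This span has dimension $\binom{n+2}{2}$, so the bound (i) is attained. Theorem~\ref{integrate} then recovers Guillemin's theorem for finite sums of odd harmonics, though not for arbitrary odd functions. In every degree, an arbitrary metric on $S^2$ has at least as many deformations as the round one.
\end{rmk}

\subsection{Metrics with the same geodesic flow}

Theorem~\ref{integrate} and Proposition~\ref{many} together give the main result.

\begin{thm}\label{flex}
Let $g$ be a Riemannian metric on a closed surface $\Sigma$ with $\chi(\Sigma)\geq0$. Suppose that $(\Sigma,g)$ is not a projective plane of constant curvature, a flat torus, or a Klein bottle with a non-zero Killing field. Then for every $r$, each $C^\infty$-neighbourhood of $g$ contains a smooth $r$-parameter family of pairwise non-isometric metrics whose geodesic flows are conjugate to that of $g$. These metrics are conformal to $g$, and each of them is joined to $g$ by a smooth path of metrics and conjugacies.
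\end{thm}

\begin{proof}
By Proposition~\ref{many} we can choose $n$ with $m=\dim\cF_n(g)\geq r+6$. Let $g_f$, for $f\in B$, be the family from Theorem~\ref{integrate}, and let $\mathrm{pr}:L^2\to\cF_n(g)$ be the orthogonal projection. We shrink $B$ so that the family extends to its closure, lies in the given neighbourhood, and $f\mapsto\mathrm{pr}(\varphi_f)$ is a diffeomorphism onto its image. It suffices to find an $r$-dimensional disc in $B$ on which the metrics are pairwise non-isometric.

An isometry between two metrics of the family belongs to the conformal group $\mathcal C$ of $g$. This is a Lie group of dimension at most $6$, and it is compact unless $\Sigma=S^2$. Call a smooth function on $B$ \textit{invariant} if it takes equal values at isometric metrics. We claim that invariant functions separate isometry classes. Fix $f_1\in B$ and put
$$
q(\tau,f)=\left\|\log\left(\tau^*g_f/g_{f_1}\right)\right\|_0^2,\qquad\tau\in\mathcal C.
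$$
As $\tau$ leaves the compact subsets of the conformal group of the sphere, its conformal factor tends to zero in measure. Hence $q(\tau,f)\to\infty$ uniformly in $f$. For a compactly supported smooth function $\beta\geq0$ with $\beta(0)>0$, the integral
$$
I(f)=\int_{\mathcal C}\beta(q(\tau,f))\,\d\tau
$$
with respect to left Haar measure is therefore smooth and invariant, and $I(f_1)>0$. If $g_{f_2}$ is not isometric to $g_{f_1}$, then $q(\cdot,f_2)$ has a positive minimum. So $I(f_2)=0$ if the support of $\beta$ is small enough, which proves the claim.

Choose invariant functions $I_1,\ldots,I_k$ whose differentials are independent at some point $f_0\in B$, with $k$ maximal. Let $\Lambda$ be a small connected piece of their common level set through $f_0$, a manifold of dimension $m-k$. By maximality, every invariant function is constant on $\Lambda$. So all $g_f$ with $f\in\Lambda$ are isometric to $g_{f_0}$. The image of $\Lambda$ under $f\mapsto\mathrm{pr}(\varphi_f)$ thus lies in the image of the smooth map
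$$
\mathcal C\to\cF_n(g),\qquad\tau\mapsto\mathrm{pr}\left(\tfrac12\log(\tau^*g_{f_0}/g)\right).
$$
Comparing Hausdorff dimensions gives $m-k\leq6$, and hence $k\geq r$. On a small $k$-dimensional disc through $f_0$ transverse to $\Lambda$, the map $(I_1,\ldots,I_k)$ is injective. The metrics parametrised by this disc are pairwise non-isometric.
\end{proof}

Flat tori are conjugacy rigid by Croke's theorem~\cite{Croke}. A metric on $\RP^2$ whose geodesic flow is conjugate to that of a round metric has only closed geodesics. By~\cite{Pries} it is round, and the period fixes the curvature. We therefore obtain:

\begin{cor}\label{rigid}
No metric on the $2$-sphere is conjugacy rigid. A metric on the projective plane or on the $2$-torus is conjugacy rigid if and only if it has constant curvature.
\end{cor}

\begin{rmk}
The conjugacies in Theorem~\ref{flex} preserve $\vartheta$ and are isotopic to the radial identification of the unit cotangent bundles. The metrics therefore have the same area, and their closed geodesics correspond to each other with the same lengths, free homotopy classes and Poincar\'e maps. In particular, no non-flat torus is determined, even locally, by its marked length spectrum together with its area and its conformal class.
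\end{rmk}

\begin{rmk}
On a Klein bottle with conformal factor independent of $\Re z$, the odd powers of $\Re p$ are first integrals. They account for all of $\cV_n^\sigma$, so $\cF_n(g)=0$ for all $n$. It would be interesting to know which of these metrics are conjugacy rigid. Another natural question is whether, on the sphere, every function of the form $X_gu$ with $u$ smooth but not polynomial is tangent to a deformation through conjugate geodesic flows.
\end{rmk}

\end{document}
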